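# Isospectral hyperbolic manifolds must have matching geodesics only in dimension two

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

All manifolds are closed and, as in [DR1], are not assumed connected. Geodesics are closed and oriented. *Isospectral* refers to the Laplacian on functions. The *length spectrum* is the list of lengths of geodesics, with multiplicities. Two hyperbolic manifolds are *almost conjugate* if they have the same number of geodesics of each length and holonomy.

**Previous results.**

- Huber [H] proved that isospectral orientable hyperbolic surfaces are almost conjugate. Doyle and Rossetti removed the orientability assumption [DR1] and then treated 2-orbifolds [DR2]. They asked whether the statement holds for manifolds of every dimension [DR1, Question 1].
- In every dimension the Laplace spectrum determines the *set* of lengths (Gangolli [G]). Kelmer [K] proved that the length spectrum determines the Laplace spectrum, and recorded the converse as open.
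- Bartel and Page [BP, Theorems A and B] found isospectral hyperbolic 3-*orbifolds* that are not representation equivalent, including a pair that is not isospectral on 1-forms. These have volumes 0.251… and 0.246…, so they are not manifolds.

To my knowledge, both the Doyle–Rossetti question and the question on length multiplicities were open for manifolds in every dimension $d\ge3$. We answer both.

**Theorem A.** *For every $d\ge3$ there are isospectral closed orientable hyperbolic $d$-manifolds with different length spectra. In particular, they are not almost conjugate. If $d=3$ or $d\ge6$, they can be taken connected.*

Thus the theorem of [DR1] holds in dimension $d\geq 2$ if and only if $d=2$. For $d=4,5$ our examples answer the question as posed in [DR1], but I do not obtain connected ones. For $d=3$ the example is explicit.

**Theorem B.** *The connected orientable hyperbolic 3-manifolds $M^\pm$ of §3 are isospectral on functions but not on 1-forms. At the length $\ell_0=2\log\frac{3+\sqrt5}2$, one has 60 geodesics of holonomy $0$, 96 of holonomy $\pi$, and no others. The other has exactly 204 geodesics, all of holonomy $\pi$.*

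The mechanism is endoscopy, discovered by Labesse and Langlands [LL]. It was related to Vignéras's examples [V] by Rajan [Ra] and in [BP]. Lemma 2 below is an instance of the Langlands–Kottwitz prestabilization (compare also [B]), and Lemma 5 is an elementary instance of the fundamental lemma. We prove both directly.

## 2. The criterion

For $\ell>0$ and a conjugacy class $A$ in $O(d-1)$, let $w_M(\ell,A)$ be the sum of the primitive lengths of the geodesics of $M$ with length $\ell$ and holonomy $A$. Put
$$D(\ell,A)=e^{(d-1)\ell/2}\det(1-e^{-\ell}A).$$
Write the eigenvalues as $(d-1)^2/4+r_j^2$. For even $f\in C_c^\infty(\mathbb R)$, the Selberg trace formula [R] reads
$$\sum_j\hat f(r_j)=\operatorname{vol}(M)\,c_d(f)+\sum_{\ell,A}\frac{w_M(\ell,A)}{D(\ell,A)}f(\ell),$$
where $c_d(f)$ does not depend on $M$. Also, the length spectrum determines the primitive length spectrum, and hence $\sum_Aw_M(\ell,A)$. This gives:

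**Lemma 1.** *Let $M,M'$ have equal volumes, and put $\Delta=w_M-w_{M'}$. If $\sum_A\Delta(\ell,A)/D(\ell,A)=0$ for all $\ell$, they are isospectral. If $\sum_A\Delta(\ell,A)\ne0$ for some $\ell$, their length spectra differ.*

We will twice use a telescoping identity. For $\chi=\pm1$ put $\kappa_0=1$ and $\kappa_j=q^j-\chi q^{j-1}$ for $j\geq1$. Then
$$\sum_{j=0}^s\chi^j\kappa_j=(\chi q)^s.\tag{1}$$

## 3. Dimension three

The notation here is local to this section. The field $k=\mathbb Q(\sqrt{-5})$ has class number 2 and Hilbert class field $L=k(i)$. Let $\chi$ be the nontrivial ideal class character of $k$. The field $L$ has class number 1 and unit group $\langle i\rangle\times\langle\frac{1+\sqrt5}2\rangle$. Its units of relative norm 1 form the group $\langle i\rangle\times\langle u\rangle$, where $u=\frac{3+\sqrt5}2$.

The primes $\mathfrak p_1=(47,\sqrt{-5}-18)$ and $\mathfrak p_2=(7,\sqrt{-5}-3)$ are inert in $L$. Let $B/k$ be the quaternion algebra ramified exactly at these primes, and let $\mathcal O$ be a maximal order. We use three consequences of strong approximation [Vo, Ch. 28]:

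- a right $\mathcal O$-ideal $I$ is principal if and only if $\chi(\operatorname{nrd}I)=1$;
- $[\mathcal O^\times:\mathcal O^1]=2$;
- the reduction map $r=(r_1,r_2):\mathcal O\to\mathbb F_{47^2}\times\mathbb F_{7^2}$ sends $\mathcal O^1$ onto $\mu_{48}\times\mu_8$.

Fix an isomorphism $\iota:\mu_4(\mathbb F_{47^2})\to\mu_4(\mathbb F_{7^2})$ and put
$$H^\pm=\{(x_1,x_2)\in\mu_{16}\times\mu_8:\ x_2^2=\iota(x_1^4)^{\pm1}\},$$
$$\Gamma^\pm=\mathcal O^1\cap r^{-1}(H^\pm),\qquad M^\pm=\Gamma^\pm\backslash\mathbb H^3.$$
Both groups contain $-1$ and are normal of index 24 in $\mathcal O^\times$.

A noncentral torsion element of $\mathcal O^1$ has order 3, 4 or 6, and both its reductions have that same order. No such pair lies in $H^\pm$. So $M^\pm$ are closed connected orientable manifolds of equal volume.

Let $\phi=1_{H^+}-1_{H^-}$. It is nonzero exactly when $x_1$ has order 16 and $x_2$ has order 8. It changes sign when one coordinate is inverted, and also when both coordinates are multiplied by elements of order 4.

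**Counting.** Let $w^\pm(t)$ be the sum of the primitive lengths of the geodesics of $M^\pm$ whose trace, up to sign, is $t$. Write $t=\lambda+\lambda^{-1}$ with $|\lambda|>1$. These geodesics have length $2\log|\lambda|$, holonomy $2\arg\lambda$, and $D=|t^2-4|$.

We may assume that $E=k(\lambda)$ is a quadratic field embedded in $B$, since otherwise $w^\pm(t)=0$. Let $\mathcal I$ be the set of fractional right $\mathcal O$-ideals with $\lambda I=I$. For $I\in\mathcal I$ with local generator $g_j$ at $\mathfrak p_j$, put
$$\phi(I)=\phi\big(r_1(g_1^{-1}\lambda g_1),\,r_2(g_2^{-1}\lambda g_2)\big).$$
Let $R_I\subset E$ be the order stabilizing $I$. Let $c(I)$ be the least positive translation length in $R_I^\times$, divided by the order of the torsion subgroup of $R_I^\times/\pm1$.

The $E^\times$-orbits of principal ideals $b\mathcal O\in\mathcal I$ correspond to the $\mathcal O^\times$-conjugacy classes of trace $t$ in $\mathcal O^1$, via $b^{-1}\lambda b$. A class contained in $\Gamma^\pm$ contributes $24c(I)$ to $w^\pm(t)$. Hence
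$$w^+(t)-w^-(t)=12\sum_{I\in E^\times\backslash\mathcal I}\big(1+\chi(\operatorname{nrd}I)\big)\phi(I)c(I).\tag{2}$$

Right multiplication by the two-sided prime above $\mathfrak p_1$ preserves $c(I)$ and negates both $\phi(I)$ and $\chi(\operatorname{nrd}I)$. So the term "1" in (2) cancels. A finite idele $e$ of $E$ preserves $\phi(I)c(I)$ and multiplies $\chi(\operatorname{nrd}I)$ by $\chi(N_{E/k}e)$. By class field theory, (2) therefore vanishes unless $E\cong L$.

For $E=L$, fix the embedding and an $\mathcal O_L$-stable ideal $I_0$, both independently of $\lambda$, and write $\phi(\lambda)=\phi(I_0)$. Since $L/k$ is unramified, $\mathcal O_k[\lambda]$ has the principal conductor $\mathfrak f=((\lambda-\lambda^{-1})/i)$, of norm $|t^2-4|$. Since $h_L=1$, the sum of $c(I)$ over one idele orbit is
$$\tfrac12\log u\cdot[\hat{\mathcal O}_L^\times:\hat R_I^\times].$$
The sum over orbits factors over the primes.

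- At each of $\mathfrak p_1,\mathfrak p_2$ there are two local orbits, and they contribute equally.
- At any other $\mathfrak p$, right ideals correspond to lattices in $L_{\mathfrak p}$. The orbits are represented by the orders of conductor $\mathfrak p^j$, for $0\le j\le\operatorname{ord}_{\mathfrak p}\mathfrak f$. The $j$-th contributes $\chi(\mathfrak p)^j\kappa_j$, with $q=N\mathfrak p$.

By (1) and $\chi(\mathfrak f)=1$,
$$w^+(t)-w^-(t)=\pm24\log u\cdot\phi(\lambda)\,|t^2-4|,\tag{3}$$
with a sign independent of $\lambda$. Since $\phi(i\lambda)=-\phi(\lambda)$, the terms for $\lambda$ and $i\lambda$ cancel after division by $D$. By Lemma 1, $M^+$ and $M^-$ are isospectral.

**The length $\ell_0=2\log u$.** A trace $a+b\sqrt{-5}$ gives this length exactly when $a^2/9+b^2=1$. Up to sign, the only possibilities are $t=3$, $\lambda=u$ and $t=\sqrt{-5}$, $\lambda=iu$. The structure of the unit group shows that these geodesics are primitive. The identities
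$$u^2+u^{-2}=7,\qquad u^4+u^{-4}=47$$
show that $u$ has order 8 modulo $\mathfrak p_2$ and order 16 modulo $\mathfrak p_1$. So $\phi(u)=-\phi(iu)\neq0$. By (3), the numbers of geodesics differ by $\pm60$ for $t=3$ and by $\mp108$ for $t=\sqrt{-5}$.

Every element of $\mathcal O^1$ with one of these traces lies in exactly one of $\Gamma^\pm$. So $w^++w^-$ is given by (2) with $\phi$ replaced by 1, and now the $\chi$-term cancels. The conductor is $(\sqrt{-5})$, a split prime of norm 5, or $(3)$, a product of two inert primes of norm 3. The total numbers are therefore $12(1+4)=60$ and $12(1+4)^2=300$. This gives the counts in Theorem B. As a check,
$$\frac{60}5+\frac{96}9=\frac{204}9.$$

In the trace formula for coexact 1-forms, each geodesic term is multiplied by the cosine of the holonomy [LiL]. Since $\frac{60}5-\frac{96}9\ne-\frac{204}9$, the 1-form spectra differ. This proves Theorem B. ∎

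## 4. Counting geodesics in higher dimensions

From now on $d\ge4$, and we write $d+1=2m+2+\varepsilon$ with $\varepsilon\in\{0,1\}$. Let $F=\mathbb Q(\sqrt5)\subset\mathbb R$, with ring of integers $\mathfrak o$ and conjugation $y\mapsto y'$. At a finite place, $\varpi$ is a uniformizer. The Hasse invariant is $h_v\langle a_1,\dots,a_n\rangle=\prod_{i<j}(a_i,a_j)_v$.

Let $V/F$ be a quadratic space of signature $(d,1)$ at the given real place and positive definite at the other. Put $G=SO(V)$, and let $\mathbf H$ be the two-sheeted hyperboloid. Call a compact open subgroup $K\subset G(\mathbb A_f)$ *free* if no nontrivial torsion element of $G(F)$ is conjugate into it. Then
$$M_K=G(F)\backslash\big(\mathbf H\times G(\mathbb A_f)/K\big)$$
is a closed orientable hyperbolic $d$-manifold. Its volume is inversely proportional to that of $K$.

**Types.** A pair $(\ell,A)$ is encoded by the polynomial
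$$P(X)=(X-e^\ell)(X-e^{-\ell})\det(X-A).$$
We need only consider $P\in\mathfrak o[X]$ of the form $(X-1)^\varepsilon$ times a reciprocal polynomial, such that the conjugate of $P$ has all its roots on the unit circle. One irreducible factor $P_0$ has the roots $e^{\pm\ell}$. By Kronecker's theorem, the roots of the other factors are roots of unity.

For even $d$, a *type* is such a $P$. For odd $d$, fix a basis of $V$. A type is then a pair $(P,\pi)$ with $\pi\in F$ and $\pi^2=\det V\cdot P(1)P(-1)$. The type of $g\in G$ consists of its characteristic polynomial and the Pfaffian $\operatorname{Pf}(g)$ of the alternating form $\langle(g-g^{-1})\cdot,\cdot\rangle$. Conjugation by a reflection negates $\operatorname{Pf}$.

A type is *regular* if $P$ is separable. Elements of the same regular type are $G$-conjugate as soon as they are $O(V)$-conjugate.

**The counting formula.** Fix a compact open subgroup $K^+=\prod K_v^+$, and give each factor volume 1. For $t$ normalizing $K^+$ and a type $\tau$, put
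$$\mathcal N(t;\tau)=\sum_\delta\operatorname{vol}\big(G_\delta(F)\backslash G_\delta(\mathbb A)\big)\int_{G_\delta(\mathbb A_f)\backslash G(\mathbb A_f)}1_{tK^+}(g^{-1}\delta g)\,dg.$$
Here $\delta$ runs over the $G(F)$-classes of type $\tau$, and $G_\delta$ is its centralizer. The archimedean measure is normalized to induce length on the axes of $\delta$ in $\mathbf H$.

Let $K$ be free and contain $K^+$ as a normal subgroup. Primitive lengths are covolumes of centralizers, so the usual unfolding gives
$$w_{M_K}(\ell,A)=\frac1{[K:K^+]}\sum_{t\in K/K^+}\ \sum_{\tau\text{ over }P}\mathcal N(t;\tau).\tag{4}$$
The local orbital integral at $v$ equals $\sum_g\operatorname{vol}(Z_{K_v^+}(g))^{-1}$, where $g$ runs over the $K_v^+$-classes in $t_vK_v^+$ that are conjugate to $\delta$.

For regular $\tau$, the centralizer is a torus $T_P$, the product of the norm-one tori attached to the irreducible factors other than $X-1$. At finite places, give its maximal compact subgroup $T^c$ volume 1. Write $\operatorname{vol}(T_P)$ for the global covolume. For $\Psi\mid P$ put
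$$I_v(\Psi)=\sum_g h_v(\ker\Psi(g))\,[T^c:Z_{K_v^+}(g)],$$
where $g$ runs over the $K_v^+$-classes of type $\tau$ in $t_vK_v^+$.

**Lemma 2.** *Let $\tau$ be regular, with irreducible factorization $P=(X-1)^\varepsilon P_0\Psi_1\cdots\Psi_\nu$. Then*
$$\mathcal N(t;\tau)=2^{-\nu}\operatorname{vol}(T_P)\sum_{\Psi\mid\Psi_1\cdots\Psi_\nu}\ \prod_{v<\infty}I_v(\Psi).$$

*Proof.* We use Milnor's description of isometries [M, §§1–2]. Let $Q$ be one of $P_0,\Psi_1,\dots,\Psi_\nu$. Put $E=F[X]/Q$, and let $E_0$ be the fixed field of $X\mapsto X^{-1}$.

Quadratic spaces with an isometry of characteristic polynomial $Q$ are the spaces $(E,\operatorname{Tr}(bz\bar z))$. They are classified by $b\in E_0^\times/NE^\times$, and the same description holds locally. The determinant does not depend on $b$. Changing the class of $b$ at one place of $E_0$ above $v$ changes $h_v$.

By class field theory, an adelic family of such classes is global exactly when $\prod_vh_v=1$, and the global class is then unique. Combined with the Hasse–Minkowski theorem, this shows that an adelic class $(\delta_v)$ of type $\tau$ contains a rational class, necessarily unique, exactly when
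$$\prod_vh_v(\ker Q(\delta_v))=1\quad\text{for every }Q.$$

By Hilbert reciprocity these products are multiplicative in $Q$. Since $V$ is global, the condition for $P_0$ follows from the others. At each real place there is one class of type $\tau$, and $\ker\Psi_j$ is positive definite, so its Hasse invariant is 1. Now detect the $\nu$ remaining conditions by averaging over characters of $\{\pm1\}^\nu$. ∎

## 5. The construction

### 5.1. Three holonomies

Let $\zeta$ be a primitive fifth root of unity. For $d\le5$ put $\Theta=1$ and $m_0=m$. For $d\ge6$ put $\Theta=X^2-(\zeta+\zeta^{-1})X+1$ and $m_0=m-1$.

Write $m_0$ as a sum of distinct powers of 2. Let $r$ be the largest, and let $s$ run over the others. For $a\in\{-1,0,1\}$ define
$$\Phi_a=\Theta\cdot(X^{2r}-aX^r+1)\prod_s(X^{2s}+1).$$
Its roots $\alpha_{a,1}^{\pm1},\dots,\alpha_{a,m}^{\pm1}$ are roots of unity. They are distinct and different from $\pm1$, even modulo any prime not dividing 30. For $d\ge6$ take $\alpha_{a,1}=\zeta$. All roots other than those of $\Theta$ have order prime to 5.

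For $k$ prime to 30, let $\Phi_{a,k}$ have as roots the $k$-th powers of these roots. Only the factor $\Theta$ changes. If $d$ is odd then $r$ is even, so the square class of $\Phi_{a,k}(1)\Phi_{a,k}(-1)$ does not depend on $a$.

Write $\Phi_{a,k}=X^m\psi_{a,k}(X+X^{-1})$. For $y=\lambda+\lambda^{-1}\in F$ we have
$$\psi_{a,k}(y)=Q_k(y)(\lambda^r+\lambda^{-r}-a),$$
where the polynomial $Q_k$ depends only on $\pm k$ modulo 5. With $(c_{-1},c_0,c_1)=(1,-2,1)$, it follows that
$$\sum_ac_a\,\psi_{a,k}(y)'=0,\qquad\sum_ac_a\,\psi_{a,k}(y)\psi_{a,k}(y)'=2Q_k(y)Q_k(y)'.\tag{5}$$
The first identity will give isospectrality. The second will separate the length spectra. Put
$$P_{a,k,y}=(X^2-yX+1)\,\Phi_{a,k}\,(X-1)^\varepsilon.$$

### 5.2. The places dividing 30

The definition of $I_v$ is purely local, so we can study it before choosing $V$.

**Lemma 3.** *For each $v\mid30$ there are a space $V_v$ of dimension $d+1$, a compact open $K_v^+\subset SO(V_v)$, an element $t_v$ normalizing $K_v^+$ and of finite order modulo it, a unit $u_v$, a nonzero ideal $\mathfrak m_v$, and constants $\gamma_v(a)\in\mathbb Q^\times$, with the following property.*

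*For the coset $t_v^kK_v^+$ and a regular type over $P_{a,k,y}$, we have $I_v(\Phi_{a,k})=0$ unless $y=\lambda+\lambda^{-1}$ with $\lambda\in u_v^k+\mathfrak m_v$. In that case $I_v(\Phi_{a,k})=\gamma_v(a)$, the numbers $y\pm2$ are squares, and $|\psi_{a,k}(y)|_v=|\psi_{a,1}(2)|_v$.*

*Proof. Step 1: a lattice $\Lambda'$ with isometries $\tau_a$ of characteristic polynomial $\Phi_a(X-1)^\varepsilon$, for all three $a$.* For $c=1,2,3$ put
$$H_c=\begin{pmatrix}0&-1\\c&c\end{pmatrix},\qquad J_c=\begin{pmatrix}0&-1\\c&0\end{pmatrix}.$$
These six matrices can be conjugated, separately, into one compact subgroup of $PGL_2(F_v)$. For $v\mid5$ they already lie in $GL_2(\mathfrak o_v)$. For $v=p\in\{2,3\}$ the residue field is $\mathbb F_{p^2}$. The matrices with $c\ne p$ are then triangularizable modulo $p$, so they conjugate into the standard Iwahori subgroup. Those with $c=p$ normalize it. Make these conjugations.

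On trace-zero matrices, $\operatorname{Ad}H_c$ has characteristic polynomial $(X-1)(X^2-(c-2)X+1)$. This handles the variable factor when $r=1$, which occurs only for even $d$.

On $(M_2,\det)$, the isometry $Y\mapsto J_cYH_c^{-1}$ has characteristic polynomial $X^4+(c-2)X^2+1$. For even $r$, take $r/2$ copies of this space, apply this isometry to one copy, and permute the copies cyclically. This gives $X^{2r}+(c-2)X^r+1$.

Add a fixed summand for the remaining factors. The three isometries lie in a common compact group, so they preserve a lattice $\Lambda'$.

*Step 2: definitions.* Let $\Lambda=\langle e_+,e_-\rangle\perp\Lambda'$, where $e_\pm$ is a hyperbolic pair, and put $V_v=F_v\Lambda$. For even $d$, scale $\Lambda'$ so that $\det V_v=(1-\sqrt5)/2$.

Choose $u=u_v$, not a root of unity, so close to 1 that every $\lambda$ with $|\lambda-1|_v\le|u-1|_v$ is a square and satisfies $|\psi_{a,k}(\lambda+\lambda^{-1})|_v=|\psi_{a,k}(2)|_v$. The last number does not depend on $k$, because $v$ is Galois stable. Since $y\pm2=(\lambda\pm1)^2/\lambda$, this gives the last two assertions.

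For a small ideal $\mathfrak m=\mathfrak m_v$, let $\tilde K$ consist of the $g\in SO(\Lambda)$ with $ge_\pm\equiv s(g)^{\pm1}e_\pm\pmod{\mathfrak m\Lambda}$ for some $s(g)\in(\mathfrak o_v/\mathfrak m)^\times$. Put $K_v^+=\ker s$ and $t_v=\operatorname{diag}(u,u^{-1})\oplus1$.

*Step 3: the case $k=1$.* Consider the compact set of $g\in t_vK_v^+$ whose characteristic polynomial is $P_{a,1,y}$ for some $y$. As $\mathfrak m$ shrinks, these sets decrease to a set of elements $\operatorname{diag}(u,u^{-1})\oplus\tau$ with $\tau$ of finite order.

So for small $\mathfrak m$, each such $g$ has simple eigenvalues $\lambda^{\pm1}\in\mathfrak o_v$ near $u^{\pm1}$. Their eigenprojections preserve $\Lambda$ and are congruent modulo $\varpi$ to the projections onto $e_\pm$. Applying the first of them to $ge_+\equiv ue_+$ gives $\lambda\in u+\mathfrak m$.

Multiplying these two eigenvalues by $z^{\pm1}$, with $z\in1+\mathfrak m$, keeps $g$ in its coset. This operation commutes with conjugation and preserves both the centralizer and $\ker\Phi_a(g)$. Hence $I_v(\Phi_a)$ does not depend on $\lambda\in u+\mathfrak m$. Nor does it depend on $\pi$: conjugate by the reflection in a vector of $\Lambda'$ whose norm has least valuation.

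By Witt cancellation, the isometry class of $\ker\Phi_a(g)$ is fixed. So $I_v$ is a finite sum of integers of one sign. It is nonzero because of the element $\operatorname{diag}(u,u^{-1})\oplus\tau_a$.

*Step 4: general $k$.* Changing $k$ modulo a high power of 30, we may assume it is prime to the pro-order of $\tilde K$. Then $g\mapsto g^k$ is a bijection $t_vK_v^+\to t_v^kK_v^+$ that commutes with conjugation and preserves centralizers and eigenspaces. This reduces the claim to Step 3. ∎

Let $\nu_a$ be the number of irreducible factors of $\Phi_a$, and put
$$C_a=2^{-\nu_a}\operatorname{vol}(T_{\Phi_a})\prod_{v\mid30}\gamma_v(a)\,|\psi_{a,1}(2)|_v.$$
The torus $T_{\Phi_a}$ is compact at infinity, where we give it volume 1. Its covolume is thus a class number divided by a number of roots of unity, and $C_a\in\mathbb Q^\times$. Choose integers $n_a$ and a number $C\ne0$ with
$$n_aC_a=Cc_a.\tag{6}$$

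### 5.3. Auxiliary places

Let $N_0$ be the least common multiple of the orders of all roots of unity of degree at most $d+1$ over $F$. Let $N$ be a multiple of $5N_0$ such that $t_v^N\in K_v^+$ for $v\mid30$. In particular $25\mid N$. Choose $\xi$ of order $N$ with $\xi^{N/5}=\zeta$.

An *auxiliary place* $v$ lies over a prime $p\equiv-1\pmod{2N}$, so $F_v=\mathbb Q_p$. Fix an embedding $\bar F\to\bar F_v$ over $F$. Let $E_v/F_v$ be the unramified quadratic extension and $U_v$ its norm-one group. Then $\mu_{2N}\subset U_v$, and reduction is injective on $\mu_{2N}$.

Let $\Lambda_v$ be the orthogonal sum of $m+1$ copies of the integers of $E_v$, numbered $0,\dots,m$, each with the norm form. If $v$ is declared *marked*, multiply the form on copy 1 by $\varpi$. For even $d$, add a unimodular line that makes the determinant $(1-\sqrt5)/2$ modulo squares. Put
$$V_v=F_v\Lambda_v,\qquad K_v^+=\{g\in SO(\Lambda_v):g\equiv1\bmod\varpi\}.$$

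Let $t\in\mu_N^{m+1}\subset U_v^{m+1}$ be diagonal, and let $Z$ be its centralizer in $K_v^+$.

**Lemma 4.** *The $K_v^+$-classes in $tK_v^+$ correspond to the $Z$-classes in $tZ$, with the same centralizers.*

*Suppose that $t$ has distinct eigenvalues. Then $I_v(\Psi)=0$ unless $tZ$ contains an element of type $\tau$, in which case we say that $\tau$ matches $t$. If it does, then $I_v(\Psi)=\pm(p+1)^{m+1}$. The sign is negative exactly when $v$ is marked and coordinate 1 of $t$ is a root of $\Psi$ modulo $v$.*

*Proof.* The group $K_v^+$ is pro-$p$, and $t$ has order prime to $p$. By Schur–Zassenhaus, the prime-to-$p$ part of any element of $tK_v^+$ is $K_v^+$-conjugate to $t$. It equals $t$ exactly on $tZ$. This proves the first claim.

If the eigenvalues are distinct, $Z$ is the pro-$p$ part of $U_v^{m+1}$, which has index $(p+1)^{m+1}$. An element of $tZ$ is then determined by its characteristic polynomial. Finally, a sum of coordinate planes has Hasse invariant $-1$ exactly when it contains the scaled plane. ∎

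For odd $d$, diagonal elements satisfy
$$\operatorname{Pf}(z_0,\dots,z_m)=\rho_v\prod_j(z_j-z_j^{-1}),\qquad\rho_v^2=(-1)^{m+1}\det V.\tag{7}$$
So in both parities, matching is unaffected by permuting the coordinates of $t$.

### 5.4. The global space

Let $J$ be the set of tuples $i=(a,\sigma,f,n)$, where $a\in\{-1,0,1\}$, $\sigma\subset\{2,\dots,m\}$, $f$ is a squarefree divisor of $N$, and $1\le n\le|n_a|$. Put $s_i=\mu(f)\operatorname{sgn}n_a$, where $\mu$ is the Möbius function.

Let $W$ be the group of order 4 generated by the swap of coordinates 0 and 1 and by their simultaneous inversion. Choose distinct auxiliary places:

- marked places $v_0$ and $v_2,\dots,v_m$;
- a place $v_1$, whose marking is decided below;
- an unmarked place $v_\omega$ for each $\omega\in W^J$.

Let $S$ consist of these places and those dividing 30.

Choose $y_0=z^2-2$ with $z\in\mathfrak o$, $|z|>2$ and $|z'|<2$, such that:

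- $y_0\equiv\zeta^2+\zeta^{-2}$ at $v_0$ and $v_1$;
- $y_0\equiv\xi+\xi^{-1}$ at the other auxiliary places;
- at each $v\mid30$, $y_0=\lambda+\lambda^{-1}$ for some $\lambda\in u_v+\mathfrak m_v$.

Each local condition on $z$ is open and nonempty, since $\mu_{2N}\subset U_v$ and $u_v$ is a square. Every nonzero ideal of $\mathfrak o$ is dense under $z\mapsto z'$, so such a $z$ exists.

Prescribe the determinant $(1-\sqrt5)/2$ for even $d$, and $(4-y_0^2)\Phi_0(1)\Phi_0(-1)$ for odd $d$. This agrees with the signatures. It also agrees with all the $V_v$, $v\in S$; for odd $d$, this is because each has an isometry with characteristic polynomial $P_{0,1,y_0}$.

For $v\notin S$ take $\Lambda_v=\langle1,\dots,1,b\rangle$, where $b$ represents the determinant and has valuation 0 or 1, and put $K_v^+=SO(\Lambda_v)$. Mark $v_1$ or not, so that the product of all Hasse invariants is 1. The existence theorem for quadratic spaces [O, 72:1] now gives a space $V/F$ with these completions. We identify $\Lambda_v$ with the completion of a fixed global lattice for almost all $v$.

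Define $g_{a,\sigma}\in G(\mathbb A_f)$ by the following components.

| Place | Component |
|---|---|
| $v\notin S$ | $1$ |
| $v\mid30$ | $t_v$ |
| $v_0,\ v_1$ | $(\zeta^2,\alpha_{a,1},\dots,\alpha_{a,m})$ |
| $v_\omega$ | $(\xi,\alpha_{a,1},\dots,\alpha_{a,m})$ |
| $v_j$, $2\le j\le m$ | as at $v_\omega$, with coordinates 1 and $j$ swapped if $j\in\sigma$ |

For odd $d$, fix a type over $P_{0,1,y_0}$. Compose the identifications $V\otimes F_v\cong V_v$ with reflections where necessary, so that this type matches $g_{0,\emptyset}$ at every auxiliary place.

### 5.5. The remaining places

Fix a type over $P_{a,k,y}$. Write $\Phi=\Phi_{a,k}$ and $\psi=\psi_{a,k}$, and put
$$\eta_v=(\psi(y),y^2-4)_v\,(\psi(2),y-2)_v\,(\psi(-2),y+2)_v.$$

**Lemma 5.** *For $v\notin S$ and the coset $K_v^+$,*
$$I_v(\Phi)=b_v\,\eta_v\,|\psi(y)|_v^{-1}.$$
*Here $b_v\ge0$ does not depend on $a$ or $\pi$. It equals 1 if $y\not\equiv\pm2$ modulo $v$, and it is positive if $y=y_0$.*

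*Proof.* Since $\Lambda_v$ has a reflection, we may count $O(\Lambda_v)$-classes with the given characteristic polynomial.

Suppose a reciprocal polynomial is separable modulo $v$ and has no root $\pm1$ there. Then there is exactly one unimodular lattice with an isometry of that characteristic polynomial, and its automorphism group is the full maximal compact torus. Indeed, it is a rank one hermitian lattice over an étale algebra, where units are norms.

*Case $y\equiv\pm2$.* Here $\psi(y)\equiv\psi(\pm2)$ is a unit, so $\eta_v=1$. Any $g$ under consideration splits $\Lambda_v=\Lambda_\Phi\perp\Lambda_y$, where $\Lambda_\Phi=\ker\Phi(g)$. It acts by $\pm1$ on the discriminant group of $\Lambda_v$, so $\Lambda_\Phi$ is unimodular and has $h_v=1$.

By cancellation, $\Lambda_y$ is determined, and up to scaling it does not depend on $a$. For even $d$ it is unimodular of rank 3. For odd $d$ we use that $\det\Lambda_\Phi=\Phi(1)\Phi(-1)$ is independent of $a$ modulo squares. Let $b_v$ be the weighted number of classes of isometries of $\Lambda_y$ with characteristic polynomial $(X^2-yX+1)(X-1)^\varepsilon$.

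Such an isometry exists when $y=y_0$. For odd $d$, $\Lambda_y$ is a scaled norm form of the maximal order of $F_v[X]/(X^2-yX+1)$. For even $d$, take the adjoint action of an element of $SL_2(\mathfrak o_v)$ of trace $z$.

*Case $y\not\equiv\pm2$.* Now $\Lambda_v$ is unimodular; for odd $d$ this follows from the existence of $\pi$. Put $s=\operatorname{ord}_v\psi(y)$. Let $\chi=1$ if $y^2-4$ is a square in $F_v$, and $\chi=-1$ otherwise. Then $\eta_v=\chi^s$. If $s=0$ there is a single class, and $I_v=1$.

If $s>0$, Hensel's lemma gives a root $y_1\in\mathfrak o_v$ of $\psi$ with $\operatorname{ord}_v(y-y_1)=s$. The lattice splits into a uniquely determined unimodular part and a unimodular part of rank 4 with characteristic polynomial $(X^2-yX+1)(X^2-y_1X+1)$.

The rank 4 part is glued from the kernels of these two factors. Both kernels are isometric to $(R,\varpi^j\operatorname{Nm})$ for the same $j\geq0$, where $R$ is the étale ring $\mathfrak o_v[X]/(X^2-yX+1)$. The gluing is a $g$-equivariant anti-isometry of their discriminant groups $R/\varpi^j$.

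Such a gluing exists exactly when $j\le s$. The gluings then form a torsor under the norm-one group of $R/\varpi^j$. This group has order $\kappa_j$, with $q=Nv$, and the norm-one group of $R$ surjects onto it. So each $j\le s$ gives one class, with index $\kappa_j$ and Hasse invariant $\chi^j$. By (1), $I_v=(\chi q)^s$. ∎

## 6. The main computation

If $t$ is diagonal at $v_0$, let $t^*$ be obtained from it by swapping coordinates 0 and 1 at $v_0$. Put
$$\mathcal D(t;P)=\sum_{\tau\text{ over }P}\big(\mathcal N(t;\tau)-\mathcal N(t^*;\tau)\big).$$

**Proposition 6.** *Let $k\in(\mathbb Z/N)^\times$. Then $\sum_\sigma\mathcal D(g_{a,\sigma}^k;P)$ vanishes unless $P=P_{a,k,y}$ for some $y\in\mathfrak o$ with $y>2$ and $|y'|<2$. In that case it equals*
$$C_a\,B_k(y)\,\psi_{a,k}(y)\,\psi_{a,k}(y)'.$$
*The numbers $B_k(y)$ do not depend on $a$, and the nonzero ones all have the same sign. Moreover $B_1(y_0)\ne0$, and $B_k(y_0)=0$ unless $k\equiv\pm1\pmod5$.*

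*Proof.* Only types that match at all auxiliary places contribute. They are regular, so Lemma 2 applies. The roots of each $\Psi$ lie in $\mu_{N_0}$. Reduction at a place $v_\omega$ shows that $\Psi\mid\Phi_{a,k}$, because $\xi^k\notin\mu_{N_0}$.

Now apply Lemma 4. At $v_0$, the difference of the two local factors vanishes unless $\alpha_{a,1}^k$ is a root of $\Psi$. At $v_j$ with $j\geq2$, the sum over the two arrangements vanishes unless both or neither of $\alpha_{a,1}^k,\alpha_{a,j}^k$ are roots of $\Psi$. So only $\Psi=\Phi_{a,k}$ survives, and $P=P_{a,k,y}$. When the type matches, the auxiliary places together contribute a nonzero constant independent of $a$, $k$ and $y$.

The number of matching types over $P_{a,k,y}$ does not depend on $a$. For even $d$, matching is a congruence condition on $y$. For odd $d$, write $y=\lambda+\lambda^{-1}$. The candidates are
$$\pi=\pm\sqrt{(-1)^{m+1}\det V}\;(\lambda-\lambda^{-1})\prod_j(\alpha_{a,j}^k-\alpha_{a,j}^{-k}).$$
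Whether they lie in $F$ does not depend on $a$, by §5.1. Which signs match does not depend on $a$, by (7).

Suppose all factors at $S$ are nonzero, and write $\psi=\psi_{a,k}$. Then $\eta_v=1$ for $v\in S$: at auxiliary places all entries of the symbols are units, and at $v\mid30$ the numbers $y\pm2$ are squares. At the first real place $\eta_v=1$. At the second, $\eta_v=\operatorname{sgn}\psi(y)'$. Hilbert reciprocity and the product formula give
$$\prod_{v\notin S,\ v<\infty}\eta_v|\psi(y)|_v^{-1}=\psi(y)\psi(y)'\prod_{v\mid30}|\psi_{a,1}(2)|_v.$$

Finally, $T_P\cong T_{X^2-yX+1}\times T_{\Phi_a}$. Lemmas 2, 3 and 5 now give the stated formula, with $B_k(y)$ equal to a fixed nonzero constant times nonnegative factors independent of $a$. For $k=1$ and $y=y_0$ these factors are positive, by the choices in §5.4 and Lemma 5. The last assertion is the matching condition at $v_0$. ∎

**Corollary 7.** *Suppose $M$ and $M^*$ have equal volumes, and $w_M-w_{M^*}$, as a function of $P$, is a nonzero constant multiple of*
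$$\sum_{i=(a,\sigma,f,n)\in J}s_i\sum_{k\in f\mathbb Z/N\mathbb Z}\mathcal D(g_{a,\sigma}^k;P).\tag{8}$$
*Then $M$ and $M^*$ are isospectral and have different length spectra.*

*Proof.* By Möbius inversion, (8) equals
$$\sum_an_a\sum_{k\in(\mathbb Z/N)^\times}\sum_\sigma\mathcal D(g_{a,\sigma}^k;P).$$
The polynomial $P_{a,k,y}$ corresponds to the length with $2\cosh\ell=y$, and it has $D(\ell,A)=\psi_{a,k}(y)(y-2)^{\varepsilon/2}$.

By Proposition 6 and (6), the two sums in Lemma 1 are therefore nonzero multiples of
$$\sum_kB_k(y)\sum_ac_a\psi_{a,k}(y)'\qquad\text{and}\qquad\sum_kB_k(y)\sum_ac_a\psi_{a,k}(y)\psi_{a,k}(y)'.$$
By (5), the first is always zero. At $y=y_0$ the second is $2Q_1(y_0)Q_1(y_0)'\sum_kB_k(y_0)$, which is nonzero. ∎

## 7. Proof of Theorem A

The case $d=3$ is Theorem B.

### Dimensions 4 and 5

For $i=(a,\sigma,f,n)$ let $K_i=\langle g_{a,\sigma}^f\rangle K^+$ and $K_i^*=\langle(g_{a,\sigma}^f)^*\rangle K^+$. Exchange the two names if $s_i=-1$. Both groups contain $K^+$ with index $N/f$.

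These groups are free. Suppose a rational torsion element is conjugate into $g_{a,\sigma}^kK^+$ or its starred version. Its eigenvalues lie in $\mu_N$, so they equal those of $g_{a,\sigma}^k$ at each auxiliary place. Comparing $v_1$ with $v_\omega$ gives $\xi^k=\zeta^{\pm2k}$. Since $25\mid N$, this forces $5\mid k$, and then $k=0$. So all eigenvalues are 1.

Let $M$ be the disjoint union, over $i\in J$, of $N/f$ copies of $M_{K_i}$, and define $M^*$ likewise. Their volumes agree, and by (4), $w_M-w_{M^*}$ equals (8). Corollary 7 applies.

### Dimensions $d\ge6$

We combine all the cyclic groups into one. For $i=(a,\sigma,f,n)\in J$, define $g_i$ by modifying $g_{a,\sigma}$ in two ways:

- at each $v_\omega$, apply $\omega_i\in W$;
- if $s_i=-1$, replace the component at $v_0$ by $(\zeta^{-1},\zeta^2,\alpha_{a,2}^{-1},\alpha_{a,3},\dots,\alpha_{a,m})$.

Inverting two coordinates, or swapping two at an unmarked place, is conjugation by an element of $SO(\Lambda_v)$. Hence
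$$\mathcal D(g_i^k;P)=s_i\,\mathcal D(g_{a,\sigma}^k;P).\tag{9}$$

The $g_i$ commute. For $x\in\mathcal A=\prod_{i\in J}f_i\mathbb Z/N\mathbb Z$ put $t(x)=\prod_ig_i^{x_i}$, which is well defined modulo $K^+$. Let
$$K=t(\mathcal A)K^+,\qquad K^*=t(\mathcal A)^*K^+.$$
Put $\theta=N/5$, a multiple of 5. At $v_\omega$, the first two coordinates of $t(x)$ are $\xi^{q_0},\xi^{q_1}$, where
$$(q_0,q_1)=\sum_ix_i\,\omega_i(1,\theta)\in(\mathbb Z/N)^2,\qquad\omega_i\in\{\pm1,\pm\mathrm{swap}\}.\tag{10}$$

**Step 1: $K$ and $K^*$ are free.** Suppose a rational torsion element is conjugate into the coset of $t(x)$ or $t(x)^*$. Comparing its eigenvalues at $v_1$ and $v_\omega$ shows that $q_0$ and $q_1$ are multiples of $\theta\sum_i x_i$, for every $\omega$.

Take $\omega$ to be the swap at one index $j$ and trivial elsewhere. Then $q_1\equiv x_j\pmod5$, so $5\mid x_j$. As this holds for all $j$, the same choice now gives $x_j=q_1=0$. Thus $x=0$, and the element is trivial.

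The argument also shows that $[K:K^+]=[K^*:K^+]=|\mathcal A|$. So $M_K$ and $M_{K^*}$ have equal volumes.

**Step 2: if $\mathcal D(t(x);P)\ne0$, then some $x_j$ is prime to 5, and $P$ vanishes at a primitive fifth root of unity.** Here $P$ need not be separable.

At $v_0$, the first two coordinates of $t=t(x)$ are $(\zeta^{2e},\zeta^e)$ for some $e$, and the others have order prime to 5. If $5\mid e$, then $t=t^*$. So $5\nmid e$, and some $x_j$ is prime to 5.

The polynomial $P$ then has simple roots $\beta_0\equiv\zeta^{2e}$ and $\beta_1\equiv\zeta^e$ in $U_{v_0}$. If either is a root of unity, it lies in $\mu_N$ and we are done. Suppose instead that both are roots of $P_0$. We show that $\mathcal D(t;P)=0$.

Let $E=F[X]/P_0$, with fixed field $E_0$. The roots $\beta_0,\beta_1$ define two distinct places of $E_0$ above $v_0$, both inert in $E$. Choose $b\in E_0^\times$ that fails to be a local norm exactly at these two places.

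Given $\delta\in G(F)$ with characteristic polynomial $P$, let $V^b$ be $V$ with the form on $\ker P_0(\delta)$ replaced by $\langle b\,\cdot,\cdot\rangle$. Fix a volume element of $V$, and divide it by $N_{E_0/F}b$ to get one for $V^b$.

At every place other than $v_0$, write $b=z\bar z$. Multiplication by $z$ on $\ker P_0(\delta)$ gives an isometry $V^b\to V$ that respects volume elements and commutes with $G_\delta$. At $v_0$ the Hasse invariant changes twice, so it is unchanged. Hence $V^b\cong V$ over $F$, and the isometry can be chosen to respect volume elements.

Transporting $\delta$ gives a well-defined $G(F)$-class $\delta^b$. The map $\delta\mapsto\delta^b$ is a bijection on classes, with inverse given by $b^{-1}$. It preserves centralizers and all local classes away from $v_0$.

At $v_0$, it exchanges the isometry classes of the planes belonging to $\beta_0$ and $\beta_1$. Swapping two planes has determinant 1. Therefore $\delta$ is conjugate to $g\in tZ$ if and only if $\delta^b$ is conjugate to $g^*\in t^*Z$. The group $Z$ is the product of two copies of the pro-$p$ part of $U_{v_0}$ and a group acting on the other coordinates, so it is invariant under the swap. By Lemma 4 the orbital integrals at $v_0$ agree. Thus $\mathcal D(t;P)=0$.

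**Step 3: if $\mathcal D(t(x);P)\ne0$, then $x$ has exactly one nonzero coordinate.** Let $j$ and the fifth root of unity $\xi^c$ be given by Step 2. Note that $5\mid c$. This root is an eigenvalue of $t(x)$ at every $v_\omega$. So for every $\omega$, one of $q_0,q_1$ in (10) equals $\pm c$.

Suppose some other $x_i$ is also prime to 5. Swap only at $j$, and choose the other signs so that $\sum_{i\ne j}\pm x_i\not\equiv0\pmod5$. Then neither $q_0$ nor $q_1$ is divisible by 5, a contradiction. So $5\mid x_i$ for all $i\ne j$.

Taking $\omega$ trivial now gives $c=\pm\theta x_j$. For $i\neq j$, take $\omega_i=\pm\mathrm{swap}$ and $\omega$ trivial elsewhere. This shows that both $\theta x_j+x_i$ and $\theta x_j-x_i$ lie in $\{\pm\theta x_j\}$. Hence
$$x_i\in\{0,-2\theta x_j\}\cap\{0,2\theta x_j\}=\{0\}.$$

By (4), (9) and Step 3, $w_{M_K}-w_{M_{K^*}}$ equals (8) divided by $|\mathcal A|$. By Corollary 7, $M_K$ and $M_{K^*}$ are isospectral and have different length spectra.

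**Step 4: passing to components.** Both $K$ and $K^*$ are normalized by the group $\mathcal U$ whose factors are:

- $U_v^{m+1}$ at the auxiliary places;
- $\{\operatorname{diag}(s,s^{-1})\oplus1:s\in\mathfrak o_v^\times\}$ at $v\mid30$;
- $SO(\Lambda_v)$ elsewhere.

At every finite place, the spinor norms of $\mathcal U$ include all units. Let $G(F)^+$ be the subgroup preserving each sheet of $\mathbf H$. Every element of $F^\times$ positive at the second real place is a spinor norm [O, 101:8]. So $G(F)$ exchanges the sheets, and every totally positive element is a spinor norm from $G(F)^+$.

The field $F$ has narrow class number 1. Strong approximation for $\operatorname{Spin}(V)$ [O, 104:4] therefore gives
$$G(\mathbb A_f)=G(F)^+\,\mathcal U\,K.$$
Thus $\mathcal U$ acts on $M_K$ by isometries, transitively on its components. The same holds for $M_{K^*}$.

Each of the two manifolds is therefore a union of isometric copies of one connected manifold. The numbers of copies agree, because they equal the multiplicity of the eigenvalue 0. So a component of $M_K$ and a component of $M_{K^*}$ are isospectral and have different length spectra. ∎
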